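# A PTAS for Weighted Disk Cover and for Weighted Ball Cover in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time approximation scheme (PTAS) for covering points by weighted disks of arbitrary radii. Previously, only a constant-factor approximation and a quasi-polynomial-time scheme were known. The same algorithm gives a PTAS for weighted hitting set of disks, weighted dominating set in disk graphs, weighted distance-$r$ dominating set in edge-weighted planar graphs, and budgeted maximum coverage by disks. The starting point is Pedersen and Wang's idea of replacing a disk by the maximal runs that it covers.

## 1. Introduction

In *weighted disk cover* we are given points and weighted disks in the plane, and we seek a minimum-weight set of disks covering the points. Local search gives a PTAS for the unweighted problem and its relatives [9, 14]. With weights, a PTAS is known for unit squares [8] and unit disks [11]. The best previous results for arbitrary radii are as follows; see also the 2026 summary in [4, Tables 1 and 2].

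| Problem | Ratio in polynomial time | Quasi-polynomial scheme |
|---|---|---|
| Weighted disk cover and hitting set | $O(1)$ [18, 6] | [13] |
| Weighted dominating set in disk graphs | $O(1)$ [9, 6] | |
| Weighted ball cover in planar graphs | $O(1)$ [5] | [16] |
| Budgeted maximum coverage by disks | $1-1/e+\Omega(1)$ [4] | |

We obtain a PTAS for every row from a single theorem.

Let $G$ be a connected $n$-vertex planar graph with positive edge lengths and shortest-path metric $d$. Let $F\subseteq V(G)$ be a set of *sites* with weights $w\ge0$. Each vertex $v$ has a nondecreasing, efficiently computable function $c_v:[0,\infty)\to[0,\infty]$. For nonempty $S\subseteq F$, put
$$\operatorname{cost}(S)=\sum_v c_v(d(v,S)).$$
Running times omit a factor polynomial in the bit length of the input.

**Theorem 1.** For every $\varepsilon\in(0,1)$, a randomized algorithm running in time $n^{\operatorname{poly}(1/\varepsilon)}$ outputs a list of subsets of $F$. With probability at least $1-2^{-n}$, for every nonempty $O\subseteq F$ of finite cost, the list contains a set $S$ with
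$$w(S)\le(1+\varepsilon)\,w(O)\qquad\text{and}\qquad \operatorname{cost}(S)\le \operatorname{cost}(O).$$

**Corollary 2.** Each of the following problems has a randomized PTAS.

1. Cover given vertices of an edge-weighted planar graph by a minimum-weight subfamily of given balls of arbitrary radii.
2. Given blue disks and weighted red disks, with radius zero allowed, find a minimum-weight set of red disks meeting every blue disk. This includes disk cover, disk hitting set, and dominating set in a disk graph given by its disks.
3. The partial-cover and budgeted maximum-coverage versions of 1 and 2.
4. Facility location in planar graphs, with arbitrary opening costs and arbitrary nondecreasing connection costs.

Radii are not enlarged. Item 4 was known when the connection cost equals the distance [7].

### The approach

Pedersen and Wang [15] solve weighted disk cover exactly when the centres lie on a line. They replace each disk by the maximal runs of consecutive points that it covers, and charge its full weight for every run. Nothing is lost, because disks cannot alternate along the line.

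We use this accounting along the cuts of a recursive decomposition. On either side of a shortest path, nearest sites cannot alternate, so they form few runs. Cutting a sequence creates at most one more run, however many sites appear on both sides of the cut. This controls the sites that are paid for in several subproblems.

As in [1], a dynamic program searches over regions of bounded description complexity. The quasi-polynomial schemes specify each cut by naming polylogarithmically many sites. We instead construct a polynomial-size family of paths such that a constant number of them always gives a cheap balanced cut (Theorem 5 and Lemma 4).

The proof also borrows Voronoi paths and their conflict sets [12, 16], the shrinking-cycle argument of Alon, Seymour and Thomas [2], Besicovitch's length–area argument, and multiplicative weights [3]. We prove the versions that we need.

## 2. Routes and runs

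Assume $n\ge4$. Add very long edges to make $G$ a simple triangulation of the sphere. Perturb the lengths so that distinct paths have distinct lengths. The original cost of connecting $v$ to a site remains nondecreasing in the perturbed distance. Throughout, $p=1.03$, and constants hidden in $O(\cdot)$ are absolute.

Fix a nonempty set $X\subseteq F$ and weights $\omega:X\to(0,1]$. Add a symbol $\bot$ with $\omega(\bot)=0$ and $d(u,\bot)=\infty$. For $g\in X\cup\{\bot\}$, let
$$\operatorname{conf}(g,u)=\{s\in X:d(u,s)<d(u,g)\}.$$

A **leg** is a shortest path $P$, possibly a single vertex, together with a *guard* $g\in X\cup\{\bot\}$ and a distinguished *far end* $x$. If $g\ne\bot$, then $P$ must be an initial part of the shortest path from $x$ to $g$. The *conflict set* of the leg is $\operatorname{conf}(g,x)$. By the triangle inequality,
$$\operatorname{conf}(g,u)\subseteq \operatorname{conf}(g,x)\qquad(u\in P).\tag{1}$$
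Thus a subpath of a leg is a leg with the same guard and no new conflicts.

A **route** is a sequence of legs, each traversed in either direction, in which each leg starts at or adjacent to the end of the previous one. A *subroute* is a contiguous portion of a route, possibly reversed. The *guard weight* of a route is the sum of $\omega(g)$ over its legs. Its **price** for a set $\Lambda\subseteq X$ is
$$\sum_{\text{legs }(P,g,x)}\Bigl(\omega(g)+\omega\bigl(\Lambda\cap\operatorname{conf}(g,x)\bigr)\Bigr).$$

A route is *simple* if its legs are vertex-disjoint, so that it traces a path. Any route can be *simplified* as follows. From the current vertex, follow the last leg containing it, stopping just before the first vertex that lies on a later leg. Then move to that vertex and repeat. The result has the same ends and uses at most one subpath of each leg, so its price is no larger.

A **run** of a sequence is a maximal block of equal consecutive terms.

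**Lemma 3.** Label each vertex of a shortest path $P$ by its nearest site in some nonempty set of sites. Then $P$ can be partitioned into two subsequences such that each, when restricted to any $m$ labels, has at most $2m$ runs.

*Proof.* All vertices on the shortest path from $u\in P$ to its label have that label. By uniqueness of shortest paths, this path never returns to $P$ after leaving it. Classify $u$ by whether the path leaves to the left or to the right. To define the sides at the ends of $P$, extend $P$ slightly into incident faces. If a label lies on $P$, its vertices are consecutive on $P$; put them in the left class.

Suppose one class contains the pattern $a,b,a,b$ with $a\neq b$. Neither label lies on $P$, and the four exit vertices $u_1,\dots,u_4$ occur in the same order. There is a path labelled $a$ from $u_1$ to $u_3$, and a path labelled $b$ from $u_2$ to $u_4$. These paths are disjoint, avoid $P$ internally, and attach to the same side of $P$. This contradicts the Jordan curve theorem.

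Finally, a sequence on $m\geq1$ symbols with no pattern $abab$ and no equal consecutive terms has length at most $2m-1$. This is the Davenport–Schinzel bound of order two [17]. ∎

## 3. Splitting regions

A **region** $Q$ is a nonempty set of faces that is connected in the dual graph. Its boundary $\partial Q$ consists of the edges with exactly one incident face in $Q$. Its *holes* are the dual components of its complement. A **split** partitions $Q$ into two regions $Q_1,Q_2$, and the edges between them form the *interface*. We use three standard consequences of planarity.

- The boundary of a hole is a simple cycle, because the hole and its complement are both connected in the dual.
- On each such cycle, the edges bordering $Q_1$ are consecutive. Otherwise dual paths in $Q_1$ and $Q_2$ would cross.
- The holes of $Q_1$ are the holes of $Q$ not adjacent to $Q_2$, together with one new hole containing $Q_2$.

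A **quadrilateral** is a closed disk bounded by a cycle of $G$, with the vertices of the cycle partitioned into four nonempty consecutive sides $\mathsf W,\mathsf N,\mathsf E,\mathsf S$. A *chord* is a path that joins two opposite sides and otherwise lies in the open disk.

A family of paths is **$\gamma$-crossing** if it contains all edges, is closed under subpaths, and every quadrilateral has a chord that is a concatenation of at most $\gamma$ members.

**Lemma 4.** For each $\gamma$ there is $k=k(\gamma)$ with the following property. Let $\mathcal P$ be $\gamma$-crossing. Let $Q$ be a region with at most 20 holes, and let $\mu$ be a probability measure on $Q$ giving each face mass at most $1/4$. Then $Q$ has a split into parts of mass between $1/4$ and $3/4$ whose interface is an edge-disjoint union of at most $k$ members of $\mathcal P$. Given an oracle for chords, the split can be found in polynomial time.

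*Proof.* We maintain a split $(Y,Q\setminus Y)$ with $\mu(Y)\ge1/4$ whose interface consists of $j\le k$ members. Initially, delete any face of $Q$ and let $Y$ be the heaviest of the at most three remaining components.

While $\mu(Y)>3/4$, we split $Y$ into $Y'$ and $Y''$, with $\mu(Y')\ge1/4$ and $Y''$ adjacent to $Q\setminus Y$. Then $(Y',Q\setminus Y')$ is a split, and we replace $Y$ by $Y'$. Let $Z$ bound the hole of $Y$ containing $Q\setminus Y$. All $j$ interface paths lie on $Z$.

*Case $j\le k-3$.* Delete a face of $Y$ adjacent to $Q\setminus Y$, and let $Y'$ be the heavier of the at most two remaining components. It has mass at least $1/4$. The new interface consists of at most $j+1$ pieces of old paths and at most two new edges.

*Case $j>k-3$.* Mark one edge on each interface path. Make the disk bounded by $Z$ that contains $Y$ into a quadrilateral with at least $j/4-2$ marks on each side. Take a chord made of at most $\gamma$ members, say from $\mathsf W$ to $\mathsf E$.

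The disk contains at most 20 holes of $Y$. Follow the chord. On first reaching the boundary of any of these holes, jump to the last vertex of the chord on that boundary. The traversed parts form at most 21 *segments*, made of at most $\gamma+20$ members in total. Apart from their ends, the segments lie in the interior of $Y$.

Cut $Y$ along the segments. Each side of a segment borders a single dual component, so there are at most 22 components. The segments and the closed holes together connect $\mathsf W$ to $\mathsf E$. Hence no component borders marks on both $\mathsf N$ and $\mathsf S$.

Take a spanning tree of the adjacency graph of the components, rooted at the component with most marks. The root has at least $j/22$ marks, and some branch has at least $(j/4-2)/21$. Separating this branch gives a split of $Y$ whose interface is a union of segments. Each part has at least $(j-8)/84$ marks. Let $Y'$ be the heavier part. Its interface with $Q\setminus Y'$ has at most
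$$j+2-\frac{j-8}{84}+\gamma+20\le j$$
members, provided $k$ is large enough.

Each iteration shrinks $Y$, so there are $O(n)$ iterations. ∎

When splitting repeatedly, we keep each hole boundary partitioned into paths called **arcs**. A split of a region with at most 20 holes cuts the old arcs in at most 40 places. Each piece goes to the part it borders. The interface paths become arcs of both parts.

We can now state the main technical result. Given $X$, $\omega$ and a parameter $L$, call $\Lambda\subseteq X$ **admissible** if
$$\sum_{s\in\Lambda}\omega(s)^p\le1\qquad\text{and}\qquad\omega(\Lambda)\le L^{p}.$$

**Theorem 5.** There are absolute constants $\gamma,L_0$ with the following property. Given $G,X,\omega$ and $L\ge\max(L_0,\log_2n)$, a randomized algorithm constructs, in time $2^{O(L)}$, a set $\Gamma$ of simple routes closed under subroutes. With probability at least $1/2$, for every admissible $\Lambda$, the routes in $\Gamma$ of price at most $\gamma$ trace a $\gamma$-crossing family.

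The algorithm does not know $\Lambda$. We first deduce Theorem 1, and then prove Theorem 5 in Sections 5 and 6.

## 4. The approximation scheme

### 4.1 The algorithm

Put the set of all zero-weight sites on the list. This handles the case $w(O)=0$.

Otherwise, guess the largest weight $w^*$ in $O$ and discard heavier sites. Round every weight up to a positive multiple of $\varepsilon w^*/n$. This increases $w(O)$ by a factor of at most $1+\varepsilon$. After scaling, the weights are integers in $[1,U]$, where $U=\lceil n/\varepsilon\rceil$.

The *thresholds* are the powers of $1.01$ from $1$ up to the first power $\tau_0\ge nU$. For a sufficiently large absolute constant $C$, set
$$K=\lceil C\varepsilon^{-35}\rceil,\qquad L=\left\lceil\max\{L_0,\ K^{34},\ \log_2 n,\ 1+\ln\tau_0\}\right\rceil.$$
Let $k=k(\gamma)$, with $\gamma$ from Theorem 5.

For each threshold $\tau$ and each $H\subseteq F$ with $|H|\le K$, apply Theorem 5 to
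$$X=\{s:w(s)<\tau\}\cup H,\qquad \omega(s)=\frac{\min(w(s),\tau)}{\tau K^{1/p}},\tag{2}$$
provided $X\ne\emptyset$. Repeat each construction and take the union of the results, so that all constructions, over all guesses, succeed with probability at least $1-2^{-n}$. Let $\Gamma^*$ be the set of all paths obtained.

Give each vertex a *home* face incident to it. A state $(Q,H,b)$ of the dynamic program consists of:

- a nonempty set $Q$ of faces whose boundary is a union of at most $K$ paths of $\Gamma^*$;
- a set $H$ of at most $K$ sites that are already paid for;
- an integer budget $0\le b\le2nU$.

To compute its value $T(Q,H,b)$, try every nonempty $H'$ with $|H'|\le K$ and $b'=b-w(H'\setminus H)\ge0$. Take the minimum of all the quantities
$$\sum_{v:\ \mathrm{home}(v)\in Q}c_v(d(v,H'))
\qquad\text{and}\qquad
T(Q_1,H',b_1)+T(Q_2,H',b'-b_1).$$
The second expression ranges over pairs of states with $Q=Q_1\sqcup Q_2$.

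By induction, a finite value comes with a set of purchased sites of weight at most $b$. Together with $H$, this set serves the vertices whose home is in $Q$ at cost at most $T(Q,H,b)$. We output these sets for $Q$ equal to all faces, $H=\emptyset$, and every $b$.

A set of faces is determined by its boundary up to complementation. The running time is therefore $n^{O(K^2)}2^{O(KL)}=n^{\operatorname{poly}(1/\varepsilon)}$.

### 4.2 A decomposition for a given solution

Fix $O$. We construct a binary tree of regions that the dynamic program can follow.

Each region $Q$ carries some **lists**. An entry of a list has a site as its *label* and is located at a face of $Q$. The root contains all faces. It has a one-entry list for each $s\in O$, labelled $s$ and located at the home of $s$. Every other list will run along an arc.

Let $\Lambda(Q)$ be the set of labels in $Q$. Let $r_t(Q)$ be the total number of runs in its lists after deleting all entries whose labels have weight less than $t$. This number is nonincreasing in $t$. With $\varphi(x)=x^p+x/L$, define
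$$M(Q,\tau)=\int_0^1 r_{x\tau}(Q)\,\varphi'(x)\,dx,$$
$$\operatorname{load}(Q,\tau)=M(Q,\tau)+\#\text{arcs}+\frac K{20}\,\#\text{holes}.$$
The load is nonincreasing in $\tau$. A change of variables gives
$$\operatorname{load}(Q,\tau/1.01)\le1.01^p\operatorname{load}(Q,\tau).$$

Let $\tau(Q)$ be the least threshold at which the load is at most $K$. It exists at the root, whose load at $\tau_0$ is at most 2. Put
$$H(Q)=\{s\in\Lambda(Q):w(s)\ge\tau(Q)\}.$$
Write $\tau=\tau(Q)$. Every label of weight at least $t$ contributes a run to $r_t(Q)$, so
$$\sum_{s\in\Lambda(Q)}\varphi\bigl(\min(w(s)/\tau,1)\bigr)\le M(Q,\tau)\le K.$$
Hence $|H(Q)|\le K$. Since $KL\le L^p$, the set $\Lambda(Q)$ is also admissible for (2) with $H=H(Q)$. Moreover, $Q$ has at most $K$ arcs and at most 20 holes.

If $\tau=1$, make $Q$ a leaf. In this case $H(Q)=\Lambda(Q)$.

**Choosing the split.** If $\tau>1$, the load exceeds $0.98K$. Distribute it as a measure $\mu$ on $Q$. For each $x$, put density $\varphi'(x)$ at the first entry of every run counted by $r_{x\tau}(Q)$. Put mass 1 on one face bordering each arc, and mass $K/20$ on one face bordering each hole.

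The construction below puts at most nine entries at a face. Each face therefore has mass at most $3K/20+O(1)$, which is less than a quarter of the total. Lemma 4 gives a split with
$$0.245K\le\mu(Q_i)\le0.75K\qquad(i=1,2).\tag{3}$$
Its interface consists of at most $k$ simple routes, each of price at most $\gamma$ for $\Lambda(Q)$.

**Updating the lists.** Consider a leg of one of these routes, with guard $g$. Label each of its vertices by the nearest site in $\Lambda(Q)\cup\{g\}$. By (1), each label is either $g$ or a member of $\Lambda(Q)$ in the leg's conflict set.

Form the two lists of Lemma 3. Each vertex contributes one entry for each edge of the route incident to it, in order along the route. Give both children a copy of these lists, locating each entry at the child's face on that edge.

Cut the old lists wherever their arcs are cut, and pass each list to the child containing its entries. The legs of a simple route are disjoint, so each of the at most 40 cuts affects at most two lists. Cutting a list adds zero or one run, for every $t$.

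It follows that $a_Q(t):=r_t(Q_1)+r_t(Q_2)-r_t(Q)$ is nonnegative. Lemma 3 and the price bound give
$$\int_0^{\tau}a_Q(t)\,dt\le 80\tau+8k\gamma\tau K^{1/p}=O(\tau K^{1/p}).\tag{4}$$

An entry that started a run still starts one after the split. Also $\varphi'\le2$ on $[0,1]$. Therefore
$$\operatorname{load}(Q_i,\tau)\le\mu(Q_i)+O(K^{1/p})+(k+40)+K/20\le K.$$
So $\tau(Q_i)$ exists and is at most $\tau(Q)$. The regions shrink, so the construction terminates.

**Every vertex is served.** We claim that
$$d(v,\Lambda(Q))\le d(v,O)\quad\text{for every vertex $v$ on a face of }Q.\tag{5}$$
This holds at the root. By induction, each newly created entry for a vertex $u$ has a label within distance $d(u,O)$ of $u$. Each boundary edge keeps the entries of both its ends, so (5) holds on $\partial Q$.

From any other $v$, follow the shortest path to its nearest site in $O$. If the path meets $\partial Q$ at $u$, then
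$$d(v,\Lambda(Q))\le d(v,u)+d(u,O)=d(v,O).$$
Otherwise all faces at that site belong to $Q$, so its original entry is in $Q$. This proves (5).

Let the dynamic program follow this tree, choosing $H'=H(Q)$ at every node where that set is nonempty. To meet the requirement $H'\neq\emptyset$ elsewhere, add a dummy site of weight zero at infinite distance, available only to the dynamic program, and choose it when $H(Q)=\emptyset$. By (5), the resulting cost is at most $\operatorname{cost}(O)$.

### 4.3 The weight of the purchases

For $t>0$, let $\nu(t)$ be the number of internal nodes with $\tau(Q)>t$. Let $\mathcal T_t$ be the subtree consisting of the root and the children of these nodes. Define
$$A(t)=\sum_{Q\text{ leaf of }\mathcal T_t}r_t(Q)
=|\{s\in O:w(s)\ge t\}|+\sum_{\substack{Q\text{ internal}\\ \tau(Q)>t}}a_Q(t),$$
and put $\Phi=\int_0^{\tau_0}A(t)\,dt$. By (4),
$$\Phi\le w(O)+O(K^{1/p})\sum_{Q\text{ internal}}\tau(Q).\tag{6}$$

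**The purchases weigh at most $\Phi$.** Let $Q'$ be a child of $Q$. By (2), every label of $Q'$ of weight at least $\tau(Q)$ belongs to $H(Q)$. So a site bought at $Q'$ has weight in $[\tau(Q'),\tau(Q))$.

Consequently, a site is bought at most once on each root-to-leaf path, and all purchases of weight at least $t$ occur in $\mathcal T_t$. For each such purchase, follow an entry of that site down to a leaf of $\mathcal T_t$. Different purchases give different pairs of a leaf and a site. There are thus at most $A(t)$ such purchases. Integrating over $t$ proves the claim.

**The thresholds have small sum.** Suppose $\nu=\nu(t)\ge1$. By (3), the $\nu+1$ leaves of $\mathcal T_t$ receive total mass at least $0.245K\nu$ from their parents. This mass has three sources.

- Arcs contribute at most $(2k+40)\nu$.
- Holes contribute at most $2\nu\cdot K/20$. Indeed, each split creates two holes. An old hole can survive only in the child receiving its mass, so it contributes to at most one leaf.
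- Runs contribute at most $\sum_{Q\text{ leaf of }\mathcal T_t}M(Q,t)$.

For $s\le t$ we have $\mathcal T_t\subseteq\mathcal T_s$. Since $a_Q(s)\ge0$, the sum of $r_s$ over the leaves of $\mathcal T_t$ is at most $A(s)$. Therefore
$$\frac K{10}\,\nu(t)\le\int_0^1A(xt)\,\varphi'(x)\,dx.$$
Integrate over $t$ and substitute $s=xt$:
$$\sum_{Q\text{ internal}}\tau(Q)=\int_0^{\tau_0}\nu(t)\,dt
\le\frac{10}K\int_0^{\tau_0}A(s)\left(\frac p{p-1}+\frac{\ln(\tau_0/s)}L\right)ds
\le\frac{360}K\,\Phi.$$
The last step uses that $A$ is constant on $(0,1]$ and that $L\ge1+\ln\tau_0$.

With (6), this gives $\Phi\le w(O)+O(K^{1/p-1})\Phi$. Since $1-1/p>1/35$, our choice of $K$ yields $\Phi\le(1+\varepsilon)w(O)\le2nU$. Rescaling $\varepsilon$ to absorb the initial rounding proves Theorem 1, assuming Theorem 5.

## 5. Splits that rarely conflict with any given site

Fix $X,\omega,L$ as in Theorem 5.

### 5.1 Frames and charts

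We need a generalization of quadrilaterals that is easy to shrink. A **frame** labels every vertex with $0$ or with a colour from $\mathsf W,\mathsf N,\mathsf E,\mathsf S$, so that the number of faces of type $0\mathsf{WN}$ is odd.

Let $I$ be the set of vertices labelled 0. Let $I_{\mathsf W}$ consist of those with a neighbour coloured $\mathsf W$, and similarly for the other colours. A **crossing** is a route inside $I$ from $I_{\mathsf W}$ to $I_{\mathsf E}$, or from $I_{\mathsf S}$ to $I_{\mathsf N}$.

A quadrilateral with no one-edge chord gives a frame. Label its interior vertices 0, its boundary vertices by their sides, and all other vertices $\mathsf W$. Exactly one boundary edge has type $\mathsf{WN}$. Among faces in the disk, only those of type $0\mathsf{WN}$ have an odd number of such edges, so there is an odd number of these faces. A simple crossing of this frame, extended by one edge at each end, is a chord.

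A **chart of size $D>0$** is a map $\psi=(f,h):I\to[0,D]^2$ satisfying
$$f=0\text{ on }I_{\mathsf W},\quad f=D\text{ on }I_{\mathsf E},\quad h=0\text{ on }I_{\mathsf S},\quad h=D\text{ on }I_{\mathsf N}.$$
Extend it affinely to all edges and faces whose vertices lie in $I$. Distances in the square use the maximum norm. A *unit chart* is integer-valued on vertices and changes by at most 1 along each edge in $I$.

**Lemma 6.** Let $\psi$ be a chart of a frame.

(a) Almost every point of the square lies in the images of an odd number of faces with all vertices in $I$.

(b) Suppose $\psi$ is a unit chart, and let $(a,a+4)\times(b,b+4)$ be a window in the square, with $a,b$ integers. Then one can compute a frame whose 0-vertices are exactly those mapped into the window. The ends of every crossing of this frame have $\psi$-distance at least 2.

*Proof.* Since a chart exists, no face contains both a 0 and two opposite colours. Under this condition,
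$$\text{the numbers of faces of types }0\mathsf{WN},\ 0\mathsf{NE},\ 0\mathsf{ES},\ 0\mathsf{SW}\text{ have the same parity.}\tag{7}$$
For example, every $0\mathsf N$ edge lies in two faces, and only the first two types have an odd number of such edges.

(a) Send the colours $\mathsf W,\mathsf E,\mathsf S,\mathsf N$ to
$$(-D/2,\,D/2),\quad(3D/2,\,D/2),\quad(D/2,\,-D/2),\quad(D/2,\,3D/2).$$
These points span a diamond circumscribed about the square. Map affinely all faces having a vertex in $I$. Every edge with an end in $I$ occurs in two of them. By (7), the mod-2 boundary of their image is therefore the boundary of the diamond. Hence almost every point of the diamond is covered an odd number of times.

Faces with a coloured vertex miss the open square. For example, a face whose only colour is $\mathsf W$ maps into the half-plane $x\le0$, and a face of type $0\mathsf{WN}$ maps into a side of the diamond.

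(b) Recolour vertices of $I$ one at a time. First give colour $\mathsf W$ to those with $f\le a$, and $\mathsf E$ to those with $f\ge a+4$. Among the rest, give $\mathsf S$ to those with $h\le b$, and $\mathsf N$ to those with $h\ge b+4$.

No recoloured vertex is adjacent to the opposite colour, so (7) continues to hold. Each step also leaves unchanged the two counts in (7) that involve the opposite colour. All four counts therefore stay odd. Finally, a crossing of the new frame runs from $f=a+1$ to $f=a+3$, or from $h=b+1$ to $h=b+3$. ∎

### 5.2 A crossing with few conflicts on average

Call a site *small* if $\omega(s)\le L^{-0.9}$, and *large* otherwise. Divide the small sites into
$$X_{\rm a}=\{s:L^{-1.2}<\omega(s)\le L^{-0.9}\},\qquad X_{\rm b}=\{s:\omega(s)\le L^{-1.2}\}.$$
For a route $R$ and a small site $s$, let $\operatorname{hit}_R(s)$ be the number of legs conflicting with $s$. For a large site, let it be 1 if some leg conflicts with $s$, and 0 otherwise. Repeated conflicts with large sites will be removed in Section 6.1.

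Put $\pi(s)=L^{-1.03}$ on $X_{\rm b}$, and $\pi(s)=\omega(s)^{0.03}$ elsewhere. Every admissible $\Lambda$ satisfies
$$\sum_{s\in\Lambda}\omega(s)\pi(s)\le2.\tag{8}$$

**Lemma 7.** Given a frame and positive numbers $y(s)$ for $s\in X$, one can find in time $\operatorname{poly}(n,L)$ a simple crossing $R$ with $O(L^2)$ legs, guard weight $O(1)$, and
$$\sum_s y(s)\frac{\operatorname{hit}_R(s)}{\pi(s)}=O\Bigl(\sum_sy(s)\Bigr).$$

*Proof.* Let $z_1=L^{0.9}$ and $z_{i+1}=z_i^{1/4}$. Let $\ell$ be least with $z_{\ell+1}\le2$. Divide the large sites into classes
$$X_i=\{s:1/z_i<\omega(s)\le1/z_{i+1}\}\quad(i<\ell),\qquad X_\ell=\{s:\omega(s)>1/z_\ell\}.$$
Normalize $y$ to have mass 1 on each nonempty class, including $X_{\rm a}$ and $X_{\rm b}$. The *exposure* of $R$ to a class is the sum of $y(s)\operatorname{hit}_R(s)$ over that class.

The *$i$-size* of a route is the vector consisting of its number of legs, its guard weight, and its exposures to $X_{\rm a},X_{\rm b},X_1,\dots,X_i$. Each coordinate is subadditive under concatenation. None increases under simplification or passage to a subroute. We construct vectors $\beta_i$ such that every frame has a crossing of $i$-size at most $\beta_i$.

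**Stage 0.** Call a leg *allowed* if its guard is small or $\bot$, and its conflict set has mass less than $L^{-1.5}$ in $X_{\rm a}$ and less than $L^{-2.2}$ in $X_{\rm b}$. Give it length $\kappa=L^{0.35}$ if its guard is in $X_{\rm a}$, and length 1 otherwise.

For each vertex $v$, list the small sites by distance from $v$. Stop when one of the two classes first reaches its stated mass. The listed sites of that class form the *core* of $v$. For each site $g$ in the core, the leg from $v$ to $g$ with guard $g$ is allowed. All these legs have the same length $\lambda(v)\in\{1,\kappa\}$.

Choose a maximal set of vertices with disjoint cores, and call them *hubs*. At most $L^{2.2}$ hubs have $\lambda=1$, and at most $L^{1.5}$ have $\lambda=\kappa$. Each $v$ is joined, through a common core site, to a hub of its own type by an allowed route of length $2\lambda(v)$. If there are no small sites, take $\lambda=1$ and a single arbitrary hub, and use legs guarded by $\bot$.

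We claim that there is a crossing made of allowed legs with length at most $D=20L^{1.1}$. Suppose not. Distances from $I_{\mathsf W}$ and $I_{\mathsf S}$ along allowed routes inside $I$, truncated at $D$, then form a chart. Here the distance from a vertex to itself is zero.

Consider a face with all vertices in $I$, and let $v$ be its vertex of largest $\lambda$. The other two vertices are within distance $2\lambda(v)$ of $v$, using one-vertex legs. If the route from $v$ to its hub stays in $I$, the image of the face lies within $4\lambda(v)$ of the hub's image. Otherwise it lies within $4\kappa$ of the boundary of the square. Lemma 6(a) gives
$$(D-8\kappa)^2\le64\,(L^{2.2}+\kappa^2L^{1.5})=128L^{2.2}.$$
This contradicts $D-8\kappa\ge12L^{1.1}$.

The crossing has at most $20L^{0.75}$ legs guarded by sites of $X_{\rm a}$. We may therefore take
$$\beta_0=\bigl(20L^{1.1},\ 40L^{-0.1},\ 20L^{-0.4},\ 20L^{-1.1}\bigr).$$
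There are polynomially many legs, so a shortest-path computation finds such a crossing.

**Stage $i\ge1$.** Put
$$m=z_i^{0.1},\qquad t=2z_i^{-1/4},\qquad D_i=4\lceil2\sqrt m\rceil+8.$$
All sites in $X_{\rm a},X_{\rm b},X_1,\dots,X_i$ have weight at most $t$.

A **hop** is a route whose exposure to $X_i$ is less than $1/m$ and whose $(i-1)$-size is at most $2\beta_{i-1}$, with an extra allowance of $2t$ in guard weight. Subroutes of hops are hops. Every edge is a hop: guard each end by its nearest site in the classes just listed, or by $\bot$ if they are all empty.

Call $v$ *bad* if some route $R$ starting at $v$ has $(i-1)$-size at most $\beta_{i-1}$ and exposure at least $1/m$ to $X_i$. Let $u_1,u_2,\dots$ be the successive vertices of the legs of $R$, and let $g_j$ be the guard at $u_j$. Order the conflicting sites of $X_i$ first by the least $j$ for which they lie in $\operatorname{conf}(g_j,u_j)$, and then by distance from $u_j$. The shortest prefix of mass at least $1/m$ is now the *core* of $v$.

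There is a hop from $v$ to each site $s$ in its core. Suppose $s$ first conflicts at $u_j$. Follow $R$ through $u_{j-1}$, and append the leg from $u_j$ to $s$ with guard $s$. Every site of $X_i$ conflicting with this route precedes $s$ in the order, so the exposure to $X_i$ is less than $1/m$. The other bounds follow from $\omega(s)\le t$ and $\operatorname{conf}(s,u_j)\subseteq\operatorname{conf}(g_j,u_j)$.

Choose a maximal set of bad vertices with disjoint cores as hubs. There are at most $m$ hubs, and every bad vertex is joined to one by two hops.

We claim that every frame has a crossing made of at most $D_i$ hops. Otherwise, truncated hop distances inside $I$ from $I_{\mathsf W}$ and $I_{\mathsf S}$ form a unit chart of size $D_i$. Each bad vertex of $I$ maps within distance 2 of the boundary of the square or of the image of a hub in $I$.

Divide $[2,D_i-2]^2$ into open windows of side 4. There are more than $4m$ windows, and each hub rules out at most four. So some window contains no bad vertex. Apply Lemma 6(b) to this window, and take a crossing of the new frame from stage $i-1$. Its first vertex is not bad, so it is a single hop inside $I$. But its ends have chart distance at least 2, a contradiction.

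Thus $\beta_i$ may be taken to be $D_i$ times the bounds defining a hop.

**Final bounds.** We have $2D_j=O(z_j^{0.05})$ and $z_i>2^{4^{\ell-i}}$. Hence
$$\prod_{j=i}^{\ell}2D_j\le 2^{O(\ell-i+1)}z_i^{1/15}=O(z_i^{0.07}).$$
The final crossing therefore has:

- $O(L^{1.163})$ legs;
- guard weight $O(L^{-0.037})+\sum_iO(z_i^{-0.18})=O(1)$;
- exposures $O(L^{-0.337})$ to $X_{\rm a}$ and $O(L^{-1.037})$ to $X_{\rm b}$;
- exposure $O(z_i^{-0.03})$ to each $X_i$.

Each exposure is $O(\pi(s))$ for every $s$ in its class. Simplifying the route and undoing the normalization gives the required inequality.

**Computation.** For each stage $i\ge1$, keep a table of known hops, closed under subroutes and initially containing the edges. Also keep the known bad vertices. When a bad vertex is discovered, make it a hub if its core is disjoint from the cores of the current hubs. Otherwise store the two hops joining it to a hub.

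A *pass* starts at stage $\ell$ with the input frame. At stage $i$, look for a crossing made of at most $D_i$ known hops. If there is none, use the argument above to find a window free of known bad vertices, and descend to stage $i-1$ with the resulting frame. Stage 0 always succeeds.

Success at stage $\ell$ finishes the computation. Otherwise, suppose the first success is at stage $i-1$. The route found either reveals a new bad vertex for stage $i$, or is a hop that we add to the table for stage $i$.

In the second case, its ends were not previously joined by a known hop. Such a hop, starting in the window, could neither leave $I$ nor change a chart coordinate by 2. Each pass thus adds a bad vertex or a new pair of endpoints at some stage, and $O(\ell n^2)$ passes suffice. ∎

### 5.3 A random split

**Lemma 8.** Let $Q,\mu$ be as in Lemma 4, and let $k_0=k(3)$. In time $\operatorname{poly}(n,L)$ one can sample a split with both masses in $[1/4,3/4]$ and with at most $k_0$ interface paths. Each path is either a single edge, or comes with a simple route having $O(L^2)$ legs and guard weight $O(1)$. Summing over these routes,
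$$\mathbb E\sum_R\operatorname{hit}_R(s)=O(\pi(s))\qquad\text{for every }s\in X.$$

*Proof.* For fixed $y$, the single edges and the simple routes satisfying the bounds of Lemma 7 form a 3-crossing family. Lemma 7 supplies its chord oracle. So Lemma 4 finds a split whose losses $\delta(s)=\sum_R\operatorname{hit}_R(s)/\pi(s)$ satisfy
$$\sum_s y(s)\delta(s)=O\Bigl(\sum_sy(s)\Bigr).$$
Also $0\le\delta(s)\le\Delta$ for some $\Delta=L^{O(1)}$.

Start with $y\equiv1$. Repeat the following $J=\lceil\Delta\log_2n\rceil$ times: find such a split, and multiply each $y(s)$ by $1+\delta(s)/\Delta$. At the end,
$$2^{\sum_j\delta_j(s)/\Delta}\le y(s)\le n\,e^{O(J/\Delta)}.$$
Every site thus has average loss $O(1)$. Output one of the $J$ splits uniformly at random. ∎

## 6. Proof of Theorem 5

For an admissible $\Lambda$, call a route **good** if
$$\sum_{s\in\Lambda}\omega(s)\operatorname{hit}_R(s)\le C_1.$$
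By (8) and Markov's inequality, we can choose the absolute constant $C_1$ so that all routes of a split from Lemma 8 are good with probability at least $1/2$.

### 6.1 Removing repeated conflicts

A good route may still have a high price, because a large site can conflict with many of its legs. We repair this using only $O(L)$ bits of information about $\Lambda$.

**Lemma 9.** Let $R$ have $O(L^2)$ legs and guard weight $O(1)$. In time $2^{O(L)}$ one can list simple routes with the same ends as $R$, with the following property. For every admissible $\Lambda$ for which $R$ is good, one of the listed routes has price $O(1)$.

*Proof.* Let $x_j$ be the far end of leg $j$, and let $B_j$ be its conflict set. If $j<j'$ and $B_j\cap B_{j'}\ne\emptyset$, let $g$ be a lightest site in this intersection. The *shortcut* $(j,j')$ replaces the part of $R$ between $x_j$ and $x_{j'}$ by two legs guarded by $g$, from $x_j$ to $g$ and from $g$ to $x_{j'}$. Their conflict sets are contained in $B_j$ and $B_{j'}$, respectively.

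Try every sequence of at most $L^{0.93}$ shortcuts with $j_1<j_1'\le j_2<j_2'\le\cdots$, and simplify the result. There are $2^{O(L^{0.93}\log L)}=2^{O(L)}$ sequences.

Fix $\Lambda$, and let $\Lambda'$ consist of its large sites that conflict with $R$. Admissibility gives $|\Lambda'|\le L^{0.9p}\le L^{0.93}$. Scan the legs in order. At leg $j$, if a later leg shares a conflicting site of $\Lambda'$ with it, shortcut to the last such leg. Otherwise move to leg $j+1$.

Each site of $\Lambda'$ conflicts with at most two visited legs. Charge a shortcut $(j,j')$ to a site of $\Lambda'\cap B_j\cap B_{j'}$. That site's last conflict is at leg $j'$, so no site is charged twice. Hence there are at most $|\Lambda'|$ shortcuts, and the new legs have guard weight at most $2\omega(\Lambda')$.

Each visited leg accounts for its own conflicts and those of at most two new legs. The price is therefore at most the original guard weight plus $8\sum_{s\in\Lambda}\omega(s)\operatorname{hit}_R(s)$, which is $O(1)$. ∎

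### 6.2 A random search

A **trial** starts with $Q$ equal to the set of all faces. It repeatedly splits $Q$ by Lemma 8 and keeps a uniformly random part, stopping when $|Q|\le3$. It cycles through the following measures, each normalized to total mass 1:

1. equal mass on all faces of $Q$;
2. unit mass on one face bordering each hole, skipped if there are fewer than 12 holes;
3. unit mass on one face bordering each arc, skipped if there are fewer than 12 arcs.

Every face has mass at most $1/4$, as required. Because of the first measure, there are $O(\log n)$ splits.

A cycle of these steps that starts with at most 12 holes has at most 13, 11 and 12 holes after its three steps. So Lemma 8 always applies. Each split adds at most $k_0+40$ arcs, and the third step retains at most three quarters of the old count. Thus every region that arises, including discarded parts, has at most $a_0$ arcs for an absolute constant $a_0$.

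Fix an integer $D>6$ with $(D-6)^2>3a_0^2+3$. Given a frame with a unit chart $\psi$ of size $D$, call $u\in I$ *central* if $\psi(u)\in[2,D-2]^2$. Call a path **long** if it contains a central vertex $u$ and a vertex $v$ such that either $v\notin I$ or $\|\psi(u)-\psi(v)\|_\infty>1$. A single edge is never long.

**Lemma 10.** Fix an admissible $\Lambda$, a frame, and a unit chart of size $D$. With probability at least $n^{-O(1)}$, a trial draws a route that is both good and long.

*Proof.* For a region $Q$, let $\Omega(Q)$ be the set of points in $(3,D-3)^2$ covered an odd number of times by images of faces of $Q$ with all vertices in $I$. We ignore sets of area zero.

Suppose $Q$ has at most $a_0$ arcs, none of them long. An edge whose image meets $(3,D-3)^2$ has central ends, so both its faces have all their vertices in $I$. The parity can therefore change only across images of edges of $\partial Q$. These images lie in at most $a_0$ unit squares, one for each arc.

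Extend each of these squares to a horizontal strip and a vertical strip. The points lying in both a horizontal and a vertical strip have total area at most $a_0^2$. The rest of $(3,D-3)^2$ is connected, and the parity is constant there. Consequently,
$$\operatorname{area}\Omega(Q)\le a_0^2\qquad\text{or}\qquad\operatorname{area}\Omega(Q)\ge(D-6)^2-a_0^2.$$
Call $Q$ *full* in the second case.

The initial region is full by Lemma 6(a). A region of at most three faces is not full. For a split, $\Omega(Q)$ is the symmetric difference of $\Omega(Q_1)$ and $\Omega(Q_2)$. So if a full region is split and no long arc appears, one of the parts is full.

At each step, with conditional probability at least $1/4$, all the routes drawn are good, and either one of them is long or the trial keeps a full part. Fullness cannot persist to the end of the trial. The success probability is therefore at least $4^{-O(\log n)}$. ∎

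### 6.3 The family $\Gamma$

There are at most $2^n5^n(D+1)^{2n}=2^{O(n)}$ triples consisting of a set $\Lambda$, a frame and a unit chart. Run $n^{O(1)}$ independent trials. By Lemma 10 and a union bound, with probability at least $1/2$ a good long route is drawn for every triple with $\Lambda$ admissible. Assume this happens.

Apply Lemma 9 to every subroute of every route drawn. Let $\Gamma$ contain all the resulting routes. Add every edge, guarding each end by its nearest site of $X$; these routes have price at most 2. Finally, close $\Gamma$ under subroutes. The construction takes time $2^{O(L)}$.

Choose $\gamma$ to be at least $D+2$ and at least the price bound in Lemma 9. Fix an admissible $\Lambda$, and call a route of $\Gamma$ *cheap* if its price is at most $\gamma$.

Suppose some frame has no crossing made of at most $D$ cheap routes with consecutive ends coinciding. Measure distance inside $I$ by the number of cheap routes in such a chain. The distances from $I_{\mathsf W}$ and $I_{\mathsf S}$, truncated at $D$, form a unit chart.

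Some good route that was drawn is long for this chart, with witnesses $u$ and $v$. Its subroute from $u$ to $v$ is good, so $\Gamma$ contains a cheap route from $u$ to $v$. Every vertex on an initial portion of this route inside $I$ has chart distance at most 1 from $u$. Since $u$ is central, none of these vertices is adjacent to a coloured vertex. The whole route therefore lies in $I$, and $\|\psi(u)-\psi(v)\|_\infty\le1$. This contradicts the choice of $u$ and $v$.

Thus every frame has a crossing made of at most $D$ cheap routes. Simplifying this chain of paths, as in Section 2, gives a simple path using at most one subpath of each. Every quadrilateral therefore has a chord made of at most $D+2\le\gamma$ cheap paths. This proves Theorem 5 and completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

**Balls.** Let $\bar r$ exceed all the radii. Represent a ball of radius $r$ by a new site attached to its centre by an edge of length $\bar r-r$. For each vertex to be covered, let $c_v(x)=0$ for $x\le\bar r$, and $c_v(x)=\infty$ otherwise. Other vertices have zero cost. Return the lightest listed set of cost zero.

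**Disks.** Draw every segment from a red centre to a blue centre, and put vertices at the intersections. In this plane graph, the distance between a red centre and a blue centre equals their Euclidean distance. Attach sites for the red disks as above. Give a blue disk of radius $\rho$ the distance threshold $\bar r+\rho$, adding the cost functions when centres coincide.

For rational input, a distance that differs from its threshold differs by at least $2^{-\operatorname{poly}(N)}$, where $N$ is the input length. Rounding edge lengths down to polynomially many bits therefore preserves all the comparisons.

**Partial cover.** Replace the cost $\infty$ by the client's profit. Return the lightest listed set whose uncovered profit is within the allowed amount.

**Budgeted coverage.** We use partial enumeration, as in [10]. Order an optimal solution greedily by marginal profit and guess its first $\lceil1/\varepsilon\rceil$ sites. Smaller solutions are enumerated directly. Remove the clients covered by the guess. Discard every site whose remaining profit exceeds the last guessed marginal profit. This keeps the rest of the optimum, and each remaining site has profit at most $\varepsilon\,\mathrm{OPT}$.

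Theorem 1 gives a set that achieves the remaining optimal profit using at most $1+\varepsilon$ times the remaining budget. Assign each covered client to one site of this set. Sort the sites by decreasing assigned profit per unit weight, and keep the longest prefix that fits the budget. This loses at most an $\varepsilon$ fraction of the profit, plus the profit of one site. The total profit is at least $(1-2\varepsilon)\mathrm{OPT}$.

**Facility location.** Return the listed set minimizing $w(S)+\operatorname{cost}(S)$. ∎

**Scope.** The algorithm is randomized, and we have not optimized its large exponent. The proof uses a planar shortest-path metric, notably in (5). It does not settle weighted cover by general pseudodisks or by halfspaces in $\mathbb R^3$.
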